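# Optimal Fourier decay on analytic sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero distribution supported on a subanalytic set is matched, in all weighted $L^p$ Fourier classes with $2\le p\le\infty$, by a smooth positive measure on an analytic submanifold of that set. Consequently the Fourier dimension of every real algebraic set and every compact analytic manifold is rational. The same holds for the critical exponent in the Agranovsky–Narayanan uniqueness problem, when it is finite. Passing to a submanifold is necessary: we construct a connected semialgebraic manifold on which a singular measure decays strictly faster than every smooth density. Finally, we prove that the Fourier dimension of any $C^\infty$ hypersurface is its maximal number of nonzero principal curvatures.

## 1. Introduction

Measures and distributions in this paper have compact support. Write $\hat u(\xi)=\langle u,e^{-i\xi\cdot x}\rangle$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and put
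$$\|u\|_{p,s}=\|\langle\xi\rangle^s\hat u\|_{L^p(\mathbb R^n)},\qquad \mathcal R(u)=\{(p,s)\in[2,\infty]\times\mathbb R:\|u\|_{p,s}<\infty\}.$$
The decay exponent of $u$ is $\beta(u)=\sup\{s:\|u\|_{\infty,s}<\infty\}$. The Fourier dimension of a null set $X$ is $\dim_FX=2\sup\beta(\mu)$, over nonzero positive measures supported in $X$. A *smooth measure* on a submanifold $N$ is $\rho\,d\mathrm{vol}_N$ with $0\le\rho\in C_c^\infty(N)$ and $\rho\ne0$.

Stationary phase describes smooth measures. The difficulty in computing $\dim_F$ is that an arbitrary, perhaps fractal, measure might do better.

### Previous results

Littman [Li] proved $\dim_FM\ge k$ for hypersurfaces with $k$ nonzero principal curvatures. Fraser, Harris and Kroon [FHK] proved equality for the light cone. Zhu [Z] conjectured that the number of nonzero curvatures gives the Fourier dimension of a hypersurface, and proved this when that number is constant.

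In higher codimension, Fraser [F2] gave general upper bounds. Denson [De] characterized the $m$-manifolds with $\dim_F=m$, showed that all others have $\dim_F\le m-\frac13$, and found the value $2/n$ for nondegenerate curves. He raised the question whether singular measures can decay faster than smooth ones, and conjectured that a smooth density on the manifold is optimal [De, §§1, 3].

The parallel $L^p$ problem asks when $X$ carries the spectrum of a nonzero $L^p$ function. Agranovsky and Narayanan [AN] showed that an $m$-manifold requires $p>2n/m$. Sharp answers are known for special classes, including constant rank hypersurfaces [G], the moment curve [GIZZ] and quadratic manifolds of codimension two [Deo]. See [BS, Deo] for further results in high codimension.

### New results

"Subanalytic" means globally subanalytic. This includes all semialgebraic sets and all compact real-analytic sets. A subanalytic family consists of the fibres of one subanalytic set.

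A *rational region* is a subset $\{s<\varphi(1/p)\}$ of $[2,\infty]\times\mathbb R$, possibly with the point $(\infty,\varphi(0))$ added. Here $\varphi$ is the minimum of finitely many affine functions with rational coefficients.

**Theorem A.** *Let $X\subset\mathbb R^n$ be subanalytic with empty interior. There is a finite set $\mathfrak F$ of rational regions with the following property. For every nonzero distribution $u$ supported in $X$, there are an analytic submanifold $N\subset X$ and a smooth measure $\sigma$ on $N$ such that*
$$\mathcal R(u)\subset\mathcal R(\sigma)\in\mathfrak F.$$
*If $X$ ranges over a subanalytic family, one finite set $\mathfrak F$ serves for all members.*

There is no curvature hypothesis and no loss at endpoints. By localization, the inclusion $\mathcal R(u)\subset\mathcal R(\sigma)$ also holds on every real-analytic submanifold, compact or not.

**Corollary B.** *Let $X\neq\emptyset$ be as in Theorem A.*

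1. *The number $\dim_FX$ is rational, and equals $2\beta(\sigma)$ for a smooth measure on an analytic submanifold of $X$.*
2. *The Fourier spectrum of $X$, in the sense of [F1], is continuous and piecewise affine on $[0,1]$, with finitely many pieces and rational coefficients.*
3. *If $X$ is closed, there is $p_c\in\mathbb Q\cup\{\infty\}$ such that, for $1\le p<\infty$, a nonzero $f\in L^p$ with $\operatorname{supp}\hat f\subset X$ exists exactly when $p>p_c$. One can then take $\hat f$ to be a smooth measure on an analytic submanifold of $X$.*

*These invariants take finitely many values in each subanalytic family, for example among real algebraic sets of bounded degree in $\mathbb R^n$.*

In contrast with part 3, there are compact subsets of the circle that carry a nonzero distribution with Fourier coefficients in $\ell^p$, but no such measure [LO].

The next theorem disproves the conjecture that smooth densities on the manifold itself are optimal. Theorem A is therefore the correct form of that principle in the analytic category.

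**Theorem C.** *There is a connected, semialgebraic, analytic submanifold $M\subset\mathbb R^{29}$ of dimension $15$ with $\dim_FM\ge28/3$, on which every smooth measure has $2\beta\le8$.*

Near the top of the range, Theorem A gives an explicit formula. For $x\in M$ and a unit normal $\theta$ at $x$, the function $y\mapsto\theta\cdot y$ on $M$ has a critical point at $x$. Let $h(x,\theta)$ be its Coxeter number: $k+1$ for $A_k$, $2k-2$ for $D_k$, and $12,18,30$ for $E_6,E_7,E_8$. Put $h(x,\theta)=\infty$ if the critical point is not simple.

**Corollary D.** *Let $M\subset\mathbb R^n$ be an analytic submanifold of dimension $1\le m<n$, and let $h=\inf_x\sup_\theta h(x,\theta)$. If $h<\infty$, then $\dim_FM=m-1+2/h$. Otherwise $\dim_FM\le m-1$.*

For hypersurfaces we need neither analyticity nor constant rank.

**Theorem E.** *The Fourier dimension of a $C^\infty$ hypersurface is the maximal rank of its second fundamental form.*

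Whether smooth measures on submanifolds are optimal for all $C^\infty$ manifolds of higher codimension is not settled here.

### Method

We replace the Fourier transform by a non-oscillatory transform. Slow decay of a smooth measure is then witnessed by one of finitely many families of curves in frequency space. Averaging over such a family and taking a Mellin residue produces a function $P$ on the manifold. This function is nonzero, and it annihilates every distribution with faster decay. Such a distribution lives on $\{P=0\}$, so we can induct on dimension.

Averaging over frequencies comes from [FHK, Z]. The use of monotonicity in Lemma 1 comes from [BGZZ]. Lemma 2 is a parametric version of the classical continuation argument in [At].

## 2. Tools

### Subanalytic geometry

A function is *constructible* if it is a polynomial in subanalytic functions and logarithms of positive subanalytic functions. We allow complex coefficients. We use four facts.

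**(S1)** Subanalytic sets have finite cylindrical decompositions into analytic cells, on which finitely many given subanalytic functions are analytic [DM]. After permuting coordinates, a cell is an analytic graph over an open cell. Fibres of cells are cells.

**(S2)** Parameter integrals of integrable subanalytic functions are constructible [CLR]. Constructible functions are definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ [DM]. Thus, if $f(\lambda,t)$ is real and constructible, the $t$-axis splits into a uniformly bounded number of intervals on which $f(\lambda,\cdot)$ is monotone and has constant sign.

**(S3)** For each $\lambda$, a constructible function $H(\lambda,\varepsilon)$ has an asymptotic expansion as $\varepsilon\downarrow0$ in terms $\varepsilon^\nu(\log\varepsilon)^j$. Each coefficient is constructible in $\lambda$.

Indeed, by the preparation theorem (see [CM, §2]), the Puiseux expansions in a subanalytic family have bounded denominators and finitely many leading exponents. Their coefficients are successive limits, hence subanalytic. Now take logarithms, sums and products.

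**(S4) Parametric rectilinearization** [CM, Theorem 1.5 and the following remark]. Let finitely many real subanalytic functions be given on a subanalytic set $S$ of points $(\lambda,a)$, with $a\in\mathbb R^d$. There are finitely many analytic subanalytic *charts*
$$a=a(\lambda,\tau,w),\qquad(\lambda,\tau)\in\Omega,\quad w\in(0,1)^k,$$
where each fibre $\Omega_\lambda$ is open in $(0,1)^{d-k}$. For fixed $\lambda$, the charts are diffeomorphisms onto disjoint open sets that cover $S_\lambda$ up to a null set.

In a chart, the Jacobian and each given function are either identically zero or of the form
$$h(\lambda,\tau)\,w^\alpha\,U(\vartheta(\lambda,\tau),w),\qquad\alpha\in\mathbb Z^k.$$
Here $h$ and $\vartheta$ are analytic and subanalytic, and $\vartheta$ is bounded. The function $U$ is positive and analytic near $\overline{\vartheta(\Omega)}\times[0,1]^k$. For each $\lambda$, $|h(\lambda,\cdot)|$ lies between two positive constants.

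### A non-oscillatory transform

Only $|s|\le n+1$ matters in Theorem A. Every measure has finite $\|\cdot\|_{p,s}$ norm for $s\le-n-1$. For $s\ge n+1$, finiteness implies $\hat u\in L^1$, which is impossible if $u\neq0$ and its support has empty interior.

Fix $L=4n+4$. For $|s|\le n+1$ and $g$ supported in a fixed bounded set, Young's inequality gives
$$\|gu\|_{p,s}\lesssim\|g\|_{C^L}\|u\|_{p,s}.\tag{1}$$
For smooth $g$ we likewise have $\mathcal R(gu)\supset\mathcal R(u)$. Writing $u=gu$ with a cutoff $g$ and using Hölder's inequality also shows that $\|u\|_{p,s}<\infty$ implies $|\hat u(\xi)|\lesssim\langle\xi\rangle^{n+1}$.

Let $K(t)=(1+it)^{-L}$ and $\omega(\kappa)=\kappa^{L-1}e^{-\kappa}/(L-1)!$. Define
$$Wu(\xi,t)=\langle u,K(\xi\cdot x-t)\rangle=\int_0^\infty\omega(\kappa)e^{i\kappa t}\hat u(\kappa\xi)\,d\kappa .$$

**Lemma 1.** *For $2\le p\le\infty$ and $|s|\le n+1$,*
$$\|\langle\xi\rangle^sWu\|_{L^p(\mathbb R^{n+1})}\lesssim\|u\|_{p,s}.$$
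*If $u$ is a measure and $Wu$ is constructible, then finiteness of the left side implies finiteness of the right side.*

*Proof.* The Hausdorff–Young and Hölder inequalities give
$$\|Wu(\xi,\cdot)\|_p\lesssim\|\omega(\kappa)\hat u(\kappa\xi)\|_{L^{p'}(d\kappa)}\lesssim\|\omega(\kappa)^{1/2}\hat u(\kappa\xi)\|_{L^p(d\kappa)}.$$
Also
$$\|\langle\xi\rangle^s\hat u(\kappa\xi)\|_{L^p(d\xi)}\le\kappa^{-n/p}\max(\kappa,\kappa^{-1})^{n+1}\|u\|_{p,s}.$$
The factor $\omega^{1/2}$ absorbs these powers of $\kappa$, which proves the inequality.

For the converse, Fourier inversion gives
$$2\pi\omega(1)\hat u(\xi)=\int Wu(\xi,t)e^{-it}dt.$$
If $f\ge0$ is integrable and monotone on an interval, then $|\int fe^{-it}dt|\lesssim\|f\|_p$. To see this, remove a unit interval at the end where $f$ is largest. By the second mean value theorem, the remaining oscillatory integral is bounded by a constant times the integral of $f$ over that unit interval.

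Applying (S2) to the real and imaginary parts of $Wu$, we get $|\hat u(\xi)|\lesssim\|Wu(\xi,\cdot)\|_p$ uniformly in $\xi$. ∎

### Mellin transforms with parameters

**Lemma 2.** *Let $F(\lambda,\varepsilon,c)$ be bounded and subanalytic on $\Lambda\times(0,1)\times[-1,1]^d$. For $\operatorname{Re}z>0$ set*
$$T(z,\lambda;\psi)=\int_0^1\!\!\int\varepsilon^{z-1}F(\lambda,\varepsilon,c)\psi(c)\,dc\,d\varepsilon.$$
*There is a subanalytic $\delta:\Lambda\to(0,1]$ with the following property. For each $R>0$ there are an integer $J$ and a polynomial $Q\ne0$ such that, for $\psi\in C^J$, the function $QT$ extends holomorphically to $|z|<R$ and satisfies*
$$|Q(z)T(z,\lambda;\psi)|\le C_R\,\delta(\lambda)^{-R-1}\|\psi\|_{C^J}.$$

What matters is that $\delta$ does not depend on $\psi$.

*Proof.* We may assume $F$ is real. Apply (S4) in the variables $(\varepsilon,c)$ to $F$ and the coordinate functions.

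The coordinates are bounded. Hence, in each chart, their monomial exponents are nonnegative and their factors $h$ are uniformly bounded. So all $w$-derivatives of $c$ are uniformly bounded, and $\varepsilon=h_0w^\alpha U_0$ with $\alpha\ge0$.

Discard charts where $F=0$, and write $F\,|\mathrm{Jac}|=h_1w^{\alpha'}U_1$. Its $L^1$ norm is bounded uniformly in $\lambda$. Therefore $\alpha'\ge0$ and $\int|h_1(\lambda,\tau)|d\tau\lesssim1$. The chart contributes
$$\int_{\Omega_\lambda}h_0^{z-1}h_1\left(\int_{(0,1)^k}w^{(z-1)\alpha+\alpha'}\,U_0^{z-1}U_1\,\psi(c)\,dw\right)d\tau.$$

In each variable $w_i$ with $\alpha_i>0$, apply repeatedly the identity
$$\int_0^1w^\gamma f\,dw=\frac{f(1)}{\gamma+1}-\frac1{\gamma+1}\int_0^1w^{\gamma+1}f'\,dw,$$
until all exponents have nonnegative real part for $|z|\le R$. Let $Q$ be the product of the denominators, over all charts. Then $Q$ times the inner integral is holomorphic and $O_R(\|\psi\|_{C^J})$ for some $J$.

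Finally, let $\delta(\lambda)$ be the minimum of $1$ and the positive numbers $\inf_\tau h_0(\lambda,\tau)$. ∎

## 3. The main dichotomy

**Proposition 3.** *Let $\Phi_b(x)=(x,\phi_b(x))$ be a subanalytic family of analytic graphs in $\mathbb R^n$, over open sets $U_b\subset(-1,1)^m$, where $1\le m<n$. There are a finite set $\mathfrak F_0$ of rational regions and a subanalytic family $\mathcal E$ of subsets of $\mathbb R^m$ of dimension less than $m$ with the following property.*

*For every $b$ and every nonzero distribution $v$ supported in $U_b$, with $u=(\Phi_b)_*v$, at least one of the following holds:*

*(i) $\mathcal R(u)\subset\mathcal R(\sigma)\in\mathfrak F_0$ for a smooth measure $\sigma$ on $\Phi_b(U_b)$;*

*(ii) a nonempty relatively open part of $\operatorname{supp}v$ lies in a member of $\mathcal E$.*

*Proof.* Throughout, $|s|\le n+1$. The objects built in Steps 1 and 2 depend only on the family.

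### Step 1. The regions of bump measures

For $\lambda=(b,y,r)$ with $\overline{B(y,r)}\subset U_b$, put
$$\chi_{y,r}(x)=(1-|x-y|^2/r^2)_+^{L+1},\qquad\mu_\lambda=(\Phi_b)_*(\chi_{y,r}\,dx).$$
The function $I(\lambda,\xi,t)=W\mu_\lambda(\xi,t)$ is bounded and constructible. We analyze its integrability as in [CM].

Apply (S4) in the variables $(\xi,t)$ to $\langle\xi\rangle$ and the subanalytic functions from which $I$ is built. In each chart,
$$\langle\xi\rangle\asymp w^{-A},\qquad d\xi\,dt\asymp w^{-A'}\,d\tau\,\frac{dw}{w_1\cdots w_k},\tag{2}$$
with $A,A'\in\mathbb Z^k$ and $A\ge0$. The constants are uniform for fixed $\lambda$, and also on compact subsets of $\Omega$. Moreover $I$ is a finite sum
$$I=\sum_\alpha(\log w)^\alpha H_\alpha(\lambda,\tau,w).\tag{3}$$
After multiplication by a fixed monomial in $w$, each $H_\alpha$ is analytic on $\Omega\times[0,1]^k$, with bounded $w$-derivatives for fixed $\lambda$.

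Choose an index $i$, and write $\varepsilon=w_i$ and $c=(y,r,\tau,(w_l)_{l\ne i})$. Expanding (3) gives
$$I\sim\sum_{\nu,j}g_{\nu,j}(b,c)\,\varepsilon^\nu(\log\varepsilon)^j.\tag{4}$$
Only integers $\nu\ge0$ occur, because $I$ is bounded. The index $j$ has a fixed finite range.

A *term* is a choice of chart, $i$, $\nu$ and $j$. Put $\gamma=A_is+A_i'/p$. Call the term *bad for $(p,s)$* if $\varepsilon^{\nu-\gamma}(\log\varepsilon)^j\notin L^p((0,1),d\varepsilon/\varepsilon)$. Explicitly, this means
$$\nu<\gamma,\qquad\text{or}\qquad\nu=\gamma\ \text{ and }\ (p<\infty\text{ or }j\ge1).\tag{5}$$
Only finitely many terms are bad for some $(p,s)$. Call these *relevant*.

**Claim.** *$\|\mu_\lambda\|_{p,s}<\infty$ if and only if, at this $\lambda$, the coefficient of every bad term vanishes identically.*

By Lemma 1 we may test whether $\langle\xi\rangle^sI\in L^p$. If a bad coefficient is nonzero, it is nonzero on an open set of $(\tau,(w_l)_{l\ne i})$. There the leading term of (4) is also bad. Then (2) and Fubini's theorem show that the norm is infinite.

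Conversely, suppose all bad coefficients vanish. Monomials in the $\log w_l$ are linearly independent over analytic germs at the origin. So $H_\alpha$ contains no negative powers, and no power $w_i^\nu$ for which $(\nu,\alpha_i)$ is bad. By Taylor's theorem, $|H_\alpha|\lesssim\prod w_i^{\nu_i}$ with no $(\nu_i,\alpha_i)$ bad. By (2), every summand of (3) then has finite weighted norm. This proves the claim.

Thus $\mathcal R(\mu_\lambda)$ is defined by requiring that a certain subset of the relevant terms is not bad. This region contains the line $s=-n-1$ and misses the line $s=n+1$. Hence the conditions with $A_i=0$ are vacuous, and at least one condition has $A_i>0$. By (5), $\mathcal R(\mu_\lambda)$ is a rational region belonging to a finite set $\mathfrak F_0$.

### Step 2. The functions $P$ and the family $\mathcal E$

Fix a relevant term. Let $\mathcal C_b\subset[-1,1]^{m+n+1}$ be the interior of the set of values of $c$ occurring for the given $b$. For $x\in U_b$ and $c\in\mathcal C_b$ set
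$$F(b,x,\varepsilon,c)=\chi_{y,r}(x)\,K(\xi\cdot\Phi_b(x)-t),$$
where $(\xi,t)$ is given by the chart. Set $F=0$ for other $c$.

Then $F$ is bounded and subanalytic, and $\int F\,dx=I$ on $\mathcal C_b$. For $c$ in a compact subset of $\mathcal C_b$, (2) gives
$$\|F(b,\cdot,\varepsilon,c)\|_{C^L}\lesssim\varepsilon^{-A_iL}.\tag{6}$$

Put $z_0=A_iL+2$ and $R_0=z_0+\nu+1$. Apply Lemma 2 with parameter $(b,x)$ and $R=z_0+R_0^2+1$, obtaining $\delta$, $Q$ and $J$. For $e=(c_0,\rho)$ with $\overline{B(c_0,\rho)}\subset\mathcal C_b$, let
$$\psi_e(c)=(1-|c-c_0|^2/\rho^2)_+^{J+1}.$$
Define $P(b,x,e)$ to be the coefficient of $(z+\nu)^{-j-1}$ in the Laurent expansion of $T(z,b,x;\psi_e)$ at $z=-\nu$. Since
$$\int_0^1\varepsilon^{z+\nu-1}(\log\varepsilon)^j\,d\varepsilon=\frac{(-1)^jj!}{(z+\nu)^{j+1}},\tag{7}$$
$P$ is a constant multiple of an asymptotic coefficient of $\int F\psi_e\,dc$. By (S2) and (S3), $P$ is constructible.

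Take a cylindrical decomposition in the order $(b,x,e)$, compatible with the domains. Choose it so that $\delta$ and all the subanalytic functions from which $P$ is built are analytic on its cells. For fixed $b$ it induces decompositions in $(x,e)$ and in $x$. Let $Z_b$ be the union of the non-open cells of $U_b$, over all relevant terms. It is relatively closed and has dimension less than $m$.

Suppose $(x_0,e)$ lies in an open cell. For $x$ near $x_0$, each logarithm in $P(b,x,e)$ can be written as
$$\log f(b,x,e)=\ell+\log\frac{f(b,x,e)}{f(b,x_0,e)},$$
with $\ell\in\mathbb R$ and the quotient in $[\frac12,2]$. The logarithm restricted to $[\frac12,2]$ is subanalytic.

Treat the numbers $\ell$, together with $b,e,x_0$ and a radius, as free parameters. We obtain one subanalytic family that contains the zero set of $P(b,\cdot,e)$ in every sufficiently small ball about $x_0$. Let $\mathcal E$ consist of its members of dimension less than $m$, for all relevant terms, together with the sets $Z_b$.

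From now on $b$ and $v$ are fixed, and we usually omit $b$.

### Step 3. Faster decay forces $Pv=0$

Suppose $\|u\|_{p,s}<\infty$, and consider a term that is bad for $(p,s)$. Let $(x_0,e)$ lie in an open cell, with $x_0\notin Z_b$. We show that
$$P(\cdot,e)\,v=0\quad\text{near }x_0.\tag{8}$$

Let $\eta$ be smooth and supported in a small neighbourhood of $x_0$, on which $P(\cdot,e)$ is analytic and $\delta$ is bounded below. Put $u_{y,r}=\Phi_*(\eta\chi_{y,r}v)$ and
$$G(\varepsilon)=\Big\langle v,\ \eta\int F(\cdot,\varepsilon,c)\psi_e(c)\,dc\Big\rangle=\int Wu_{y,r}(\xi,t)\,\psi_e(c)\,dc .$$
These pairings are defined, because $\hat v(\zeta)=\hat u(\zeta,0)=O(\langle\zeta\rangle^{n+1})$.

By (1), $\|u_{y,r}\|_{p,s}$ is bounded on the support of $\psi_e$. Apply Hölder's inequality in $c$. Then, for each $(y,r)$, change variables by (2) and use Lemma 1. This gives
$$\varepsilon^{-\gamma}G(\varepsilon)\in L^p((0,1),d\varepsilon/\varepsilon).$$
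Hence $\mathcal M(z)=\int_0^1\varepsilon^{z-1}G(\varepsilon)\,d\varepsilon$ is holomorphic for $\operatorname{Re}z>-\gamma$, and
$$|\mathcal M(-\gamma+a)|\lesssim a^{-1+1/p}\qquad(a\downarrow0).\tag{9}$$

Write $T_z(x)=T(z,b,x;\psi_e)$. By (6), $T_z$ is bounded in $C^L$ for $|z-z_0|\le1$, and there
$$\mathcal M(z)=(2\pi)^{-m}\int\hat v(-\zeta)\,\widehat{\eta T_z}(\zeta)\,d\zeta.\tag{10}$$
The holomorphic function $z\mapsto Q(z)\widehat{\eta T_z}(\zeta)$ is $O(\langle\zeta\rangle^{-L})$ on $|z-z_0|\le1$. By Lemma 2 it is $O(1)$ on $|z-z_0|\le R_0^2$. Hadamard's three circles theorem shows that it is $O(\langle\zeta\rangle^{-L/2})$ on $|z-z_0|\le R_0$.

Since $L/2-(n+1)>m$, formula (10) continues $\mathcal M$ meromorphically to $|z-z_0|<R_0$. This disc contains $-\nu$. By Cauchy's formula, the coefficient of $(z+\nu)^{-j-1}$ there is $\langle v,\eta P(\cdot,e)\rangle$.

This coefficient vanishes in each case of (5):

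- If $\nu<\gamma$, then $\mathcal M$ is holomorphic at $-\nu$.
- If $\nu=\gamma$ and $p<\infty$, then (9) excludes a pole.
- If $\nu=\gamma$, $p=\infty$ and $j\ge1$, then (9) allows at most a simple pole.

As $\eta$ was arbitrary, (8) follows.

### Step 4. Slow decay of smooth measures forces $P\ne0$

If $\operatorname{supp}v\subset Z_b$, then (ii) holds. Otherwise choose $x_0\in\operatorname{supp}v\setminus Z_b$.

By (1), the regions $\mathcal R(\mu_{b,x_0,r})$ increase as $r$ decreases. They lie in a finite set, so they equal one region $\mathcal R_0$ for all $r\le r_0$. Decrease $r_0$ so that the closure of $V=B(x_0,r_0)$ avoids $Z_b$.

If $x_0\in B(y,r)\Subset V$, comparison with smaller and larger balls centred at $x_0$ gives $\mathcal R(\mu_{b,y,r})=\mathcal R_0$. In the same way, $\mathcal R(\sigma)=\mathcal R_0$ for every smooth measure on $\Phi(V)$ whose density is positive at $\Phi(x_0)$. So (i) holds if $\mathcal R(u)\subset\mathcal R_0$.

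Otherwise take $(p,s)\in\mathcal R(u)\setminus\mathcal R_0$. By the Claim, each ball with $x_0\in B(y,r)\Subset V$ has a nonzero bad coefficient. There are finitely many bad terms. By Fubini's theorem, one of their coefficients, say $g=g_{\nu,j}$, is nonzero on a set of $c$ of positive measure with $B(y,r)\Subset V$.

Boundaries of subanalytic sets are null, so this set meets $\mathcal C_b$, where $g$ is continuous. Thus $\int g\psi_e\,dc\ne0$ for all $e$ in a nonempty open set, and we may assume that $B(y,r)\Subset V$ throughout $\operatorname{supp}\psi_e$. For these $e$,
$$\int_VT(z,b,x;\psi_e)\,dx=\int_0^1\varepsilon^{z-1}\int I\,\psi_e\,dc\,d\varepsilon.$$
The function $\delta$ is bounded below on $V$, so Lemma 2 allows us to take Laurent coefficients under the integral on the left. On the right, (4) holds uniformly on $\operatorname{supp}\psi_e$. By (7),
$$\int_VP(x,e)\,dx=(-1)^jj!\int g\,\psi_e\,dc\ne0.$$

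Therefore $P$ is nonzero on a set of $(x,e)$ of positive measure with $x\in V$. So $P\not\equiv0$ on some open cell $\Gamma$ whose projection meets $V$. Since $V$ is connected and avoids $Z_b$, that projection contains $x_0$.

If $P(\cdot,e)$ vanished near $x_0$ for every $e$ with $(x_0,e)\in\Gamma$, then all derivatives of $P$ would vanish at these points. Analyticity would give $P\equiv0$ on $\Gamma$. Hence $P(\cdot,e)$ has a nonzero analytic germ at $x_0$ for some such $e$.

Its zero set in a small ball about $x_0$ belongs to $\mathcal E$. By (8), it contains the part of $\operatorname{supp}v$ in that ball. This is (ii). ∎

## 4. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* We prove the statement for families, by induction on the maximal dimension of a member. We may always multiply $u$ by a smooth function, provided the product is nonzero. By translating, cutting off and enlarging the family, we may assume that all members lie in $(-1,1)^n$.

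By (S1), the family splits into finitely many families of analytic graphs. Cells are countable unions of compact sets. So Baire's theorem gives a nonempty relatively open part of $\operatorname{supp}u$ contained in one graph $\{x''=\phi_b(x')\}$. After a cutoff, $u$ is supported in that graph.

Since $u$ has finite order, there is a maximal multi-index $\alpha$ with $(x''-\phi_b(x'))^\alpha u\ne0$. Replace $u$ by this product. It is annihilated by every component of $x''-\phi_b(x')$, so it has the form $(\Phi_b)_*v$.

If the graph is a point, $u$ is a multiple of a Dirac mass. Its region is rational, with $\varphi(1/p)=-n/p$.

Otherwise apply Proposition 3. In case (i) we are done. In case (ii), a nonzero cutoff of $u$ is supported in $\Phi_b(E\cap U_b)\subset X$ for some $E\in\mathcal E$. These sets form a subanalytic family of smaller dimension, independent of $u$. The induction hypothesis applies to it and contributes finitely many further regions. ∎

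*Proof of Corollary B.* Consider the regions in $\mathfrak F$ that are realized by smooth measures on analytic submanifolds of $X$. Let $\varphi_X$ be the maximum of their functions $\varphi$. It is continuous and piecewise affine with rational coefficients.

By Theorem A, $\dim_FX=2\varphi_X(0)$, which proves part 1.

For $0<\theta\le1$, the Fourier spectrum at $\theta$ is the supremum of those $a$ for which $\int_{|\xi|>1}|\hat\mu|^{2/\theta}|\xi|^{a/\theta-n}d\xi<\infty$ for some nonzero positive $\mu$ on $X$. At $\theta=0$ it is $\dim_FX$. So it equals $n\theta+2\varphi_X(\theta/2)$, which proves part 2.

For part 3, we may cut off $\hat f$. Then $f\in L^q$ for all $q\ge p$. Since $X$ is null, no $p\le2$ is admissible. The admissible exponents therefore form the open, upward closed set $\{2<p<\infty:\varphi_X(1/p)>0\}$. If it is nonempty, its endpoint is rational. ∎

## 5. Proof of Theorem C

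The example exploits the failure of semicontinuity of real oscillation indices, a phenomenon discovered by Varchenko [V].

Let $\mathbb E$ be the $14$-dimensional real space of traceless Hermitian $3\times3$ quaternionic matrices, with $\langle X,Y\rangle=\operatorname{Re}\operatorname{tr}XY$. Consider Cartan's isoparametric cubic
$$C(X)=\tfrac13\operatorname{Re}\operatorname{tr}X^3,\qquad\nabla C(X)=X^2-\tfrac13|X|^2\,\mathrm{Id}.$$
Define
$$M=\big\{\big(X,\ \nabla C(X)+tX,\ C(X)+t|X|^2\big):X\in\mathbb E\setminus\{0\},\ t\in\mathbb R\big\}.$$
This is a connected, semialgebraic, analytic submanifold of $\mathbb R^{29}$ of dimension $15$. Let $N\subset M$ be the submanifold $t=0$.

Every $X$ can be diagonalized by a unitary quaternionic matrix, and such conjugations preserve $C$ and the inner product. At $X=\operatorname{diag}(x_1,x_2,x_3)$,
$$\tfrac12D^2C(X)[H,H]=\sum_ix_iH_{ii}^2+\sum_{i<j}(x_i+x_j)|H_{ij}|^2.\tag{11}$$
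On the plane $\sum H_{ii}=0$, the first sum has determinant $x_1x_2+x_2x_3+x_3x_1=-|X|^2/2$. If $X\ne0$, at most one of the numbers $x_i+x_j$ vanishes. Hence
$$\operatorname{rank}D^2C(X)\ge10\qquad(X\ne0).\tag{12}$$

**Fast decay on $N$.** Let $\rho$ be a smooth bump in the punctured unit ball of $\mathbb E$. The corresponding measure on $N$ has Fourier transform
$$\int e^{-i(\langle a,X\rangle+\langle b,\nabla C(X)\rangle+\lambda C(X))}\rho(X)\,dX.$$
Let $R=|(a,b,\lambda)|$ be large. If $|a|\gg|b|+|\lambda|$, integration by parts gives rapid decay. So assume $R\asymp|b|+|\lambda|$. The Hessian of the phase is $D^2C(\lambda X+b)$.

If $|b|\ge2|\lambda|$, then $|\lambda X+b|\asymp R$. By (12), stationary phase in ten variables gives $O(R^{-5})$, uniformly in the linear term.

Otherwise $R\asymp|\lambda|$, and the phase is $\lambda C(Z)$ plus an affine function of $Z=X+b/\lambda$. Decompose smoothly into dyadic shells $|Z|\asymp r\lesssim1$. By rescaling and (12), a shell contributes
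$$O\big(r^{14}\min(1,(Rr^3)^{-5})\big).$$
The sum over shells is $O(R^{-14/3})$. Thus $\dim_FM\ge28/3$.

**Slow decay on $M$.** Let $\sigma$ be a smooth measure on $M$. Choose $(X_0,t_0)$ with $t_0\ne0$ where its density is positive. The function $f(Z)=C(Z)+t_0|Z|^2$ is critical along the $8$-manifold
$$\Sigma=\{2t_0(\mathrm{Id}-3ee^*):e\in\mathbb H^3,\ |e|=1\}.$$
This is checked directly at $\operatorname{diag}(-4t_0,2t_0,2t_0)$. The Hessian of $f$ there is given by (11) with $(x_i)$ replaced by $(-3t_0,3t_0,3t_0)$. It has rank $6$, so its kernel is the tangent space of $\Sigma$.

The matrix $X_0$ has unit eigenvectors $e_+$ and $e_-$ with eigenvalues of opposite signs. Along the curve $e=e_+\cos\theta+e_-\sin\theta$, the function $\langle X_0,Z\rangle=-6t_0\,e^*X_0e$ on $\Sigma$ has a simple zero. Call it $Z_0$.

Put $S=X_0-Z_0$, $Z=X-S$ and $g(Z)=\langle S+Z,Z\rangle$. Then $g(Z_0)=0$. Since $|Z|$ is constant on $\Sigma$, the differential of $g|_\Sigma$ at $Z_0$ equals that of $\langle X_0,Z\rangle$, and is nonzero.

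The following is the restriction to $M$ of an affine function on $\mathbb R^{29}$:
$$\big(C(X)+t|X|^2\big)-\langle S,\nabla C(X)+tX\rangle+\langle X,\nabla C(S)\rangle-C(S)-t_0\langle S,X-S\rangle.$$
Expanding $C(X-S)$ shows that it equals
$$f(Z)+(t-t_0)\,g(Z).$$
Near $(Z_0,t_0)$ this phase is critical along the $7$-manifold $\{Z\in\Sigma,\ g(Z)=0,\ t=t_0\}$. Its Hessian has rank $6+2=8$, because $dg$ is nonzero on the kernel of $D^2f$. So the critical manifold is nondegenerate, of codimension $8$.

Let $\eta\ge0$ be a cutoff with small support, positive at $(X_0,t_0)$. Stationary phase gives $|\widehat{\eta\sigma}(\xi)|\asymp|\xi|^{-4}$ along the corresponding ray. Hence $\beta(\sigma)\le\beta(\eta\sigma)\le4$. ∎

## 6. Proof of Theorem E

We use a variant of Denson's estimate for slabs [De]. Write $B_r$ for the ball of radius $r$ about $0$ in $\mathbb R^m$, and identify measures on a graph with their projections.

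**Lemma 4.** *Let $\mu\ge0$ be a measure on the graph of $\phi$, with $|\hat\mu(\xi)|\lesssim\langle\xi\rangle^{-s}$ and $s\geq0$. Let $\theta$ be a unit vector and $A$ an invertible affine map of $\mathbb R^m$. If $\theta\cdot\phi$ is within $\delta$ of an affine function $\ell$ on $A(B_{2m})$, then $\mu(A(B_m))\lesssim\delta^s$.*

*Proof.* Fix a bump $\eta\ge0$ supported in $B_{2m}$ and equal to $1$ on $B_m$. Then
$$\mu(A(B_m))\lesssim\Big|\int\eta(A^{-1}x)\,e^{i(\theta\cdot\phi-\ell)/\delta}\,d\mu\Big|\lesssim\|\hat\eta\|_1\sup_{|\xi|\ge1/\delta}|\hat\mu(\xi)|.\qquad∎$$

Let $k$ be the maximal rank. The lower bound $\dim_F\ge k$ is Littman's theorem.

For the upper bound we may localize. So let $\mu\ne0$ be a positive measure on the graph of a smooth function $f$ over a ball in $\mathbb R^m$, with $\operatorname{rank}D^2f\le k$ on a larger ball. Assume $|\hat\mu(\xi)|\lesssim\langle\xi\rangle^{-s}$.

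Call an open convex set *$h$-flat* for a function if, on that set, the function is within $h$ of an affine function. We cover the ball by few flat sets. The method is polynomial approximation and induction on scales, as in [LY].

**Polynomials of Hessian rank at most $k$.** Let $\mathcal P$ be the compact set of polynomials of degree at most $D$ that are bounded by $1$ on $B_1$. Suppose $P\in\mathcal P$ has maximal Hessian rank $k'\le k$.

On the dense open set where the rank is $k'$, the fibres of $\nabla P$ are locally affine $(m-k')$-planes [HN]. Since $P$ is a polynomial, $\nabla P$ is constant on each whole plane. These planes form the image of the map $x\mapsto x+\ker D^2P(x)$. This image is a semialgebraic set of dimension at most $k'$, with complexity bounded in terms of $D$ and $m$.

By the entropy bound for semialgebraic sets [YC], the planes meeting $B_m$ have an $r$-net of size $O_D(r^{-k'})$. The $O(r)$-neighbourhoods of the planes in this net cover $B_m$. By Taylor's theorem, their intersections with $B_m$ are $O_D(r^2)$-flat. Thus, for every $\Lambda>1$,
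$$B_m\text{ is covered by at most }C_D\Lambda^k\text{ sets that are }\tfrac12\Lambda^{-2}\text{-flat for }P.\tag{13}$$

By compactness of $\mathcal P$, there is $\epsilon_0(D,\Lambda)>0$ with the following property. If $P\in\mathcal P$ and all $(k+1)$-minors of $D^2P$ are at most $\epsilon_0$ in absolute value on $B_1$, then (13) holds with $\Lambda^{-2}$ in place of $\frac12\Lambda^{-2}$.

**Iteration.** Fix $\kappa>0$. Choose $D$ with $\kappa(D-1)\ge2$, and then $\Lambda>1$ with $\Lambda^{2\kappa}\ge C_D$. For small $\delta$, cover the ball by $O(\delta^{-m\kappa})$ open cubes of side $\delta^\kappa$. On a fixed dilate of each cube, $f$ differs from its Taylor polynomial $P$ of degree $D$ by $O(\delta^2)$ in $C^2$.

Suppose a convex subset $E$ of the cube is $h$-flat for $P$, with affine approximant $\ell$ and $\delta\le h\le1$. John's theorem gives an affine map $A$ with $B_1\subset A^{-1}E\subset B_m$. Its linear part has norm at most $1$.

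The polynomial $h^{-1}(P-\ell)\circ A$ belongs to $\mathcal P$. On $B_1$ its Hessian is within $O(\delta)$ of the Hessian of $h^{-1}f\circ A$, which has rank at most $k$. So its $(k+1)$-minors are below $\epsilon_0$ when $\delta$ is small. Hence $E$ is covered by at most $C_D\Lambda^k$ convex subsets that are $h\Lambda^{-2}$-flat.

Start with the cube and $h=1$, and iterate until $h<\delta$. This produces $O(\delta^{-k/2-\kappa})$ sets per cube. For each final set, equivalence of norms on polynomials shows that $P$, and hence $f$, is within $O(\delta)$ of an affine function on $A(B_{2m})$. Lemma 4 now gives
$$0<\|\mu\|\lesssim\delta^{\,s-k/2-(m+1)\kappa}.$$
Letting $\delta\to0$ and then $\kappa\to0$ gives $s\le k/2$. ∎

## 7. Proof of Corollary D

Submanifolds of dimension less than $m$ have Fourier dimension at most $m-1$. By Theorem A, applied locally, it therefore suffices to study smooth measures on $M$ itself.

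At a simple critical point with Coxeter number $h'$, Duistermaat [Du] proved the estimate $O(\lambda^{-(m-1)/2-1/h'})$, uniformly in smooth deformations of the phase, for amplitudes with small support. If $h<\infty$, choose a point $x$ attaining the infimum that defines $h$. Compactness of the sphere of directions gives a smooth measure near $x$ with $\beta\ge(m-1)/2+1/h$.

Conversely, let $\sigma$ have positive density at $x$, and let $\theta$ be a unit normal there. We show that
$$\beta(\sigma)\le\frac{m-1}2+\frac1{h(x,\theta)}.\tag{14}$$
Let $k$ be the corank of the critical point. For $k=0$, (14) follows from stationary phase.

For $k\ge3$, the height function varies by $O(\delta)$ on a box with $m-k$ sides of length $\delta^{1/2}$ and $k$ sides of length $\delta^{1/3}$. Lemma 4 gives $\beta(\sigma)\le m/2-k/6\le(m-1)/2$.

For $k=1,2$, the splitting lemma writes the height function, up to a constant, as a nondegenerate quadratic form plus a germ $g$ in the remaining $k$ variables. Put $a=(k-1)/2+1/h(x,\theta)<1$. In every neighbourhood of $0$,
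$$|\{|g|<\delta\}|\gtrsim\delta^{a}.\tag{15}$$
This follows from Arnold's classification [AGV]:

- A simple germ is quasihomogeneous in suitable coordinates, with weights summing to $a$.
- A non-simple analytic germ with $k=1$ is zero.
- A non-simple analytic germ with $k=2$ is, in suitable coordinates, either $y_1^2y_2$ or of weighted order at least $1$ for the weights $(\frac14,\frac14)$ or $(\frac13,\frac16)$.

Multiply $\sigma$ by a smooth function so that its density is a product of bumps in the split coordinates. The quadratic variables then contribute a factor of size exactly $\lambda^{-(m-k)/2}$.

If (14) failed, the image of the remaining bump under $g$ would have Fourier decay of some order $a'\in(a,1)$. It would therefore give mass $O(\delta^{a'})$ to $[-\delta,\delta]$, contradicting (15). Taking the infimum over $\theta$ in (14) completes the proof. ∎

## References

- [AN] M. Agranovsky, E. K. Narayanan, *$L^p$-integrability, supports of Fourier transforms and uniqueness for convolution equations*, J. Fourier Anal. Appl. 10 (2004).
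- [AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of Differentiable Maps*, Vol. I, Birkhäuser, 1985.
- [At] M. Atiyah, *Resolution of singularities and division of distributions*, Comm. Pure Appl. Math. 23 (1970).
- [BGZZ] S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, *A stationary set method for estimating oscillatory integrals*, arXiv:2103.08844.
- [BS] C. Bi, R. Sun, *$L^p$ integrability of functions with Fourier support on high codimension manifolds*, arXiv:2610.39739.
- [CM] R. Cluckers, D. J. Miller, *Lebesgue classes and preparation of real constructible functions*, J. Funct. Anal. 264 (2013); arXiv:1209.3439.
- [CLR] G. Comte, J.-M. Lion, J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. 44 (2000).
- [De] J. Denson, *The maximum codimension of a Salem submanifold*, arXiv:2606.25157.
- [Deo] S. Deodhar, *$L^p$ integrability and spectral complexity of manifolds with higher codimension*, arXiv:2611.15970.
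- [DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).
- [Du] J. J. Duistermaat, *Oscillatory integrals, Lagrange immersions and unfolding of singularities*, Comm. Pure Appl. Math. 27 (1974).
- [F1] J. M. Fraser, *The Fourier spectrum and sumset type problems*, Math. Ann. 390 (2024).
- [F2] J. M. Fraser, *Quantitative flatness and obstructions in Fourier analysis*, arXiv:2606.13170.
- [FHK] J. M. Fraser, T. Harris, N. Kroon, *On the Fourier dimension of $(d,k)$-sets and Kakeya sets with restricted directions*, Math. Z. 301 (2022).
- [G] K. Guo, *On the $p$-thin problem for hypersurfaces of $\mathbb R^n$ with zero Gaussian curvature*, Canad. Math. Bull. 36 (1993).
- [GIZZ] S. Guo, A. Iosevich, R. Zhang, P. Zorin-Kranich, *$L^p$ integrability of functions with Fourier support on a smooth space curve*, arXiv:2311.11529.
- [HN] P. Hartman, L. Nirenberg, *On spherical image maps whose Jacobians do not change sign*, Amer. J. Math. 81 (1959).
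- [LO] N. Lev, A. Olevskii, *Wiener's "closure of translates" problem and Piatetski-Shapiro's phenomenon*, Ann. of Math. 174 (2011).
- [LY] J. Li, T. Yang, *Decoupling for smooth surfaces in $\mathbb R^3$*, arXiv:2110.08441.
- [Li] W. Littman, *Fourier transforms of surface-carried measures and differentiability of surface averages*, Bull. Amer. Math. Soc. 69 (1963).
- [V] A. Varchenko, *Newton polyhedra and estimation of oscillating integrals*, Funct. Anal. Appl. 10 (1976).
- [YC] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.
- [Z] J. Zhu, *Fourier dimension of constant rank hypersurfaces*, arXiv:2410.09711.
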